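\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathcal K}
\newcommand{\cc}{\mathfrak c}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
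\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Amenable W*-superrigid groups]{Amenable W*-superrigid groups and a rigid hyperfinite II$_1$ factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an amenable ICC group can be recovered from its von Neumann algebra. The group of measurable maps from $[0,1]$ to $A_5$, taken modulo null sets and regarded as a discrete group, is locally finite and W*-superrigid.

Twisting a related group by a $2$-cocycle, we obtain in ZFC a hyperfinite II$_1$ factor with trivial fundamental group, no outer automorphisms and no anti-automorphisms. Farah and Hirshberg had constructed such a factor assuming Jensen's diamond principle. We also find simple locally finite W*-superrigid groups of the least possible cardinality $\aleph_1$.

The proofs carry the uniformization method from the rigidity theory of Roe algebras over to group von Neumann algebras.
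\end{abstract}

\subjclass[2020]{46L36, 46L10, 20F50, 03E75}
\keywords{W*-superrigidity; hyperfinite factors; locally finite groups}
\maketitle

\section{Introduction}

This paper is about a rigidity phenomenon for hyperfinite II$_1$ factors. With separable predual there is only one such factor, and it retains nothing of the data used to build it. We shall see that without separability it may retain all of it. We prove a \emph{superrigidity} theorem for certain locally finite groups, and use it to construct \emph{rigid} hyperfinite factors.

\subsection{The Superrigidity Theorem: background and statement}
A discrete group $G$ is \emph{W*-superrigid} if every discrete group $H$ with $L(H)\cong L(G)$ is isomorphic to $G$. The first ICC examples are due to Ioana, Popa and Vaes \cite{IPV}, and many others have followed, see for instance \cite{BV,CIOS,DV}. These groups are countable, and hence necessarily non-amenable: by Connes' theorem \cite{Con}, all countable amenable ICC groups give the same factor $R$. For locally finite groups this goes back to Murray and von Neumann \cite{MvN}.

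Uniqueness fails for uncountable density. Farah and Katsura \cite{FK} showed that there are $2^\kappa$ hyperfinite II$_1$ factors of each uncountable density character $\kappa$. One may then ask whether an amenable ICC group can be W*-superrigid. We know of no earlier example, and our first result gives an explicit one.

\begin{alphthm}[cf.\ Corollary \ref{cor:A}]\label{thm:A}
Let $K$ be a non-abelian finite simple group, and let $G$ be the discrete group of measurable maps $[0,1]\to K$ modulo null sets. Then $G$ is locally finite, ICC and W*-superrigid.

More precisely, let $H$ be any discrete group and $\theta\colon L(G)\to L(H)$ a $*$-isomorphism. Then there are a unitary $w\in L(H)$ and an isomorphism $\delta\colon G\to H$ with $\theta(u_g)=wv_{\delta(g)}w^*$ for all $g\in G$. Moreover, $L(G)$ has trivial fundamental group.
\end{alphthm}

\subsection{Rigid hyperfinite factors}
The factor $R$ has fundamental group $\mathbb R_{>0}$, has many outer automorphisms, and is isomorphic to its opposite. Farah and Hirshberg \cite{FH} constructed a hyperfinite II$_1$ factor of density character $\aleph_1$ for which all three properties fail. Their construction uses Jensen's principle $\diamondsuit$, and it leaves open whether such a factor exists in ZFC. We show that it does.

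\begin{alphthm}[cf.\ Theorem \ref{thm:rigid}]\label{thm:B}
There is a hyperfinite II$_1$ factor $M$ of density character $2^{\aleph_0}$ such that:
\begin{enumerate}[(i)]
\item $M$ has trivial fundamental group;
\item $M^{\op}$ is not isomorphic to any amplification of $M$;
\item every automorphism of $M$ is inner.
\end{enumerate}
\end{alphthm}

Since $\diamondsuit$ implies $2^{\aleph_0}=\aleph_1$, this contains the existence theorem of \cite{FH}. Most of it holds at $\aleph_1$ with no assumption on the continuum.

\begin{alphthm}[cf.\ Theorem \ref{thm:aleph} and Corollary \ref{cor:aleph}]\label{thm:C}
Every locally finite group of cardinality at most $\aleph_1$ embeds into a simple, locally finite, W*-superrigid group of cardinality $\aleph_1$. There is a hyperfinite II$_1$ factor of density character $\aleph_1$ satisfying (i) and (ii) of Theorem \ref{thm:B}.
\end{alphthm}

\begin{remark}
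We do not know whether ZFC also gives property (iii) at density character exactly $\aleph_1$.
\end{remark}

\subsection{The route to superrigidity}
The strategy comes from the work of Mart\'inez and Vigolo on Roe algebras \cite{MV}, which builds on \cite{SW,BF}. There, each operator in the image of an isomorphism is close to one of finite propagation. A Baire category argument makes the propagation uniform over a whole family of operators. Uniformity forces large matrix coefficients, and from these one recovers the spaces. We replace propagation by the \emph{number of non-zero Fourier coefficients}, and proceed in three steps.

\smallskip\noindent\textbf{Uniformization.}
Each unitary $\theta(u_g)$ is close in $\|\cdot\|_2$ to an element with finitely many Fourier coefficients. Our groups contain infinite direct products, and the Baire argument of \cite[Chapter 6]{MV} bounds the number of coefficients on a large subset of such a product. Commutators then cut this subset down to a whole direct factor of $G$. This use of commutators comes from the study of uncountable cofinality in groups \cite{KT,Ber,Cor}.

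\smallskip\noindent\textbf{Concentration.}
On that direct factor, every $\theta(u_g)$ has a Fourier coefficient of a definite size. The approximations cannot be multiplied over many factors, because their errors add up. We prove instead that the existence of large coefficients passes to direct products (Proposition \ref{prop:glue}), and deduce that it holds on all of $G$.

\smallskip\noindent\textbf{Conjugacy.}
Large coefficients force $\theta$ to come from a group isomorphism. For countable groups this is the height criterion of Ioana--Popa--Vaes \cite[Theorem 3.1]{IPV}, extended to corners in \cite{KV} and to cocycle twists in \cite{DV}. We include a proof that does not use countability. Its first half, based on comultiplication, follows those papers.

\smallskip
Non-separability has been a source of rigidity for II$_1$ factors before, for instance for the non-amenable free products in \cite{BDIP}.

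\subsection{Structure of the paper}
Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:unif} proves the uniformization theorem, and Section \ref{sec:conc} deals with concentration and conjugacy. These two sections are independent, and are combined in Section \ref{sec:super}. Theorems \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:rigid} and \ref{sec:aleph}.

\medskip\noindent\textbf{Assumptions and notation:}
we work in ZFC and write $\cc=2^{\aleph_0}$. Groups are discrete and of arbitrary cardinality, and ICC groups are non-trivial. We put $[g,h]=ghg^{-1}h^{-1}$, and $W^L$ is the set of products of at most $L$ elements of $W$. Inner products are linear in the first variable. A II$_1$ factor is \emph{hyperfinite} if it is generated by a directed family of finite-dimensional $*$-subalgebras. Density characters refer to $\|\cdot\|_2$.

\section{Operator algebraic preliminaries}\label{sec:prelim}

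\subsection{Twisted group von Neumann algebras}
Given a normalized $2$-cocycle $c\colon G\times G\to\T$, the algebra $L_c(G)$ is generated by unitaries $u_g$ with $u_gu_h=c(g,h)u_{gh}$, which form an orthonormal basis for the trace $\tau$. It is hyperfinite if $G$ is locally finite, and has density character $|G|$ if $G$ is infinite. The map $u_g\mapsto u_g^*$ identifies $L_{\bar c}(G)$ with $L_c(G)^{\op}$. Conjugating Fourier coefficients gives a conjugate-linear $*$-isomorphism $x\mapsto\bar x$ from $L_c(G)$ onto $L_{\bar c}(G)$.

\begin{lemma}\label{lem:icc}
Let $G$ be ICC, $G_0\leq G$ a subgroup of finite index, and $Q=L_{c_1}(G)\bar\otimes\cdots\bar\otimes L_{c_m}(G)$. A normal functional on $Q$ that is invariant under $\Ad(u_g\otimes\cdots\otimes u_g)$ for all $g\in G_0$ is a multiple of the trace. An element of $Q$ commuting with these unitaries is a scalar.
\end{lemma}
\begin{proof}
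The absolute values of the functional on the canonical unitaries form a $c_0$-function on $G^m$. It is constant on the orbits of simultaneous conjugation by $G_0$, and all orbits except that of the identity are infinite. For the second claim, consider $\tau(x\,\cdot)$.
\end{proof}

In particular, $L_c(G)$ is a II$_1$ factor whenever $G$ is ICC.

\begin{convention}\label{conv}
Throughout, $G$ and $H$ are ICC groups with $2$-cocycles $c$ and $d$. We let $N=L_d(H)$, with canonical unitaries $v_h$, and write $x(h)=\langle x,v_h\rangle$ for $x\in L^2(N)$. We fix a non-zero projection $p\in N$ and a $*$-isomorphism
\[
\theta\colon L_c(G)\to pNp,\qquad\text{and put}\quad a_g=\theta(u_g).
\]
\end{convention}

\begin{definition}
We call $\theta$ \emph{standard} if $p=1$ and there are a unitary $w\in N$, an isomorphism $\delta\colon G\to H$ and a function $\chi\colon G\to\T$ such that $a_g=\chi(g)wv_{\delta(g)}w^*$ for all $g\in G$.
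\end{definition}

\subsection{Height and sparse approximations}
Following \cite{IPV}, the \emph{height} of $x\in N$ is $\hgt(x)=\max_h|x(h)|$.

\begin{definition}
A subgroup $G_0\leq G$ is \emph{concentrated} if $\inf_{g\in G_0}\hgt(a_g)>0$.
\end{definition}

\begin{notation}
Given $\varepsilon>0$ and $k\in\N$, let $W(\varepsilon,k)$ be the set of those $g\in G$ for which $\|a_g-y\|_2\leq\varepsilon$ for some contraction $y\in N$ with at most $k$ non-zero Fourier coefficients.
\end{notation}

These sets are symmetric and increase with $k$. By Kaplansky's density theorem, they cover $G$ for each fixed $\varepsilon$.

\begin{lemma}\label{lem:sparse}
Let $G_0\leq G$ be a subgroup.
\begin{enumerate}[(i)]
\item If $G_0\subseteq W(\varepsilon,k)^L$ and $L\varepsilon\leq\|p\|_2/2$, then $G_0$ is concentrated.
\item If a finite index subgroup of $G_0$ is concentrated, then so is $G_0$.
\end{enumerate}
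\end{lemma}
\begin{proof}
(i) Multiplying the approximating contractions shows that, for $g\in G_0$, the element $a_g$ is within $L\varepsilon$ of an element supported on a set $S$ of size at most $k^L$. Since $\|a_g\|_2=\|p\|_2$, the part of $a_g$ supported on $S$ has $2$-norm at least $\|p\|_2/2$. Hence $\hgt(a_g)\geq k^{-L/2}\|p\|_2/2$.

(ii) If $x$ is a contraction, $y\in N$, and $y_0$ has finite support, then
\[
\hgt(xy)\leq\hgt(x)\sum_h|y_0(h)|+\|y-y_0\|_2 .
\]
Thus $\hgt(a_{g_n})\to0$ implies $\hgt(a_{g_nf})\to0$ for each fixed $f$. After passing to a subsequence, one choice of $f$ moves all the $g_n$ into the finite index subgroup.
\end{proof}

\section{The uniformization theorem}\label{sec:unif}

\subsection{Definitions and setup}
We work with the following groups.

\begin{notation}\label{not:boolean}
Let $X$ be the Stone space of a non-trivial atomless $\sigma$-complete Boolean algebra, and fix $x_0\in X$. Let $K\neq1$ be a finite perfect group with trivial centre, and $K_0\leq K$ a perfect subgroup. We put
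\[
G(X,x_0,K,K_0)=\{f\in C(X,K)\mid f(x_0)\in K_0\}.
\]
For such a group $G$, the support $\supp f=\{x\mid f(x)\neq1\}$ is clopen. Given a clopen set $b$, we let $G_b=\{f\in G\mid\supp f\subseteq b\}$. We write $k_b$ for the function equal to $k\in K$ on $b$ and to $1$ elsewhere.
\end{notation}

A countable family of clopen sets has a join, namely the closure of its union. If each member of one such family is disjoint from each member of another, then the two joins are disjoint.

\begin{lemma}\label{lem:boolean}
The group $G=G(X,x_0,K,K_0)$ is locally finite. If $b$ is clopen and non-empty, then $G=G_b\times G_{X\smallsetminus b}$, and $G_b$ is perfect and ICC.
\end{lemma}
\begin{proof}
Finitely many elements of $G$ are constant on the pieces of a finite clopen partition, so they generate a subgroup of some $K^n$. The product decomposition is clear. The group $G_b$ is generated by copies of $K$ and possibly one copy of $K_0$, so it is perfect.

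A non-trivial $f\in G_b$ is equal to some $k\neq1$ on a non-empty clopen set $b'\subseteq b\smallsetminus\{x_0\}$. Choose $l\in K$ not commuting with $k$. The elements $l_{b''}$, for $b''\subseteq b'$ clopen, conjugate $f$ to infinitely many distinct elements.
\end{proof}

\subsection{The Baire argument}
\begin{theorem}[Uniformization]\label{thm:unif}
Let $G=G(X,x_0,K,K_0)$, and let $(b_i)_{i\in\N}$ be pairwise disjoint clopen sets. Then $G_{b_i}$ is concentrated for some $i$.
\end{theorem}
\begin{proof}
The joins of the sets with even and with odd index are disjoint. Keeping only one of these two families, we may assume that $x_0\notin\bigvee_ib_i$.

Since $K$ is finite and perfect, there are $k_1,\dots,k_m\in K$ such that every element of $K$ has the form
\begin{equation}\label{eq:commutators}
[y_1,k_1]\cdots[y_m,k_m],\qquad y_1,\dots,y_m\in K.
\end{equation}
Indeed, it suffices to list the elements of $K$ sufficiently many times and to take $y_j=1$ in the unused positions. Let $\varepsilon=\|p\|_2/(8m)$.

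Consider the restriction map $r\colon G\to\Pi=\prod_iG_{b_i}$. It is surjective: given $(f_i)\in\Pi$, the clopen sets $\bigvee_i(b_i\cap f_i^{-1}(k))$, for $k\in K$, are pairwise disjoint and avoid $x_0$, so they define a preimage. Give each $G_{b_i}$ the discrete topology. Then $\Pi$ is completely metrizable, and it is the union of the sets $r(W(\varepsilon,k))$. By the Baire Category Theorem, one of these sets is dense in a non-empty basic open set.

That open set constrains only finitely many coordinates. Choosing any other coordinate $i$, we see that every element of $G_{b_i}$ agrees on $b_i$ with an element of $W(\varepsilon,k)$. Enlarging $k$, we may also assume that $t_j=(k_j)_{b_i}$ belongs to $W(\varepsilon,k)$ for $j=1,\dots,m$.

Let $f\in G_{b_i}$. Applying \eqref{eq:commutators} to each value of $f$, we can write $f=[y_1,t_1]\cdots[y_m,t_m]$ with $y_j\in G_{b_i}$. Since $t_j$ is trivial outside $b_i$, the commutator $[y_j,t_j]$ depends only on the restriction of $y_j$ to $b_i$. We may therefore replace each $y_j$ by an element of $W(\varepsilon,k)$. This shows that $G_{b_i}\subseteq W(\varepsilon,k)^{4m}$, and Lemma \ref{lem:sparse}(i) applies.
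\end{proof}

\section{Rigidity for concentrated subgroups}\label{sec:conc}

In this section $G$ is any ICC group, as in Convention \ref{conv}.

\subsection{Concentration and fixed vectors}
Let $\bar N=L_{\bar d}(H)$. For $m\in\{3,5\}$, consider the factor $N_m=N\bar\otimes\bar N\bar\otimes\cdots\bar\otimes N$ with $m$ alternating legs. For $x\in N$ put $x^{[m]}=x\otimes\bar x\otimes\cdots\otimes x$. The assignment $v_h\mapsto v_h^{[m]}$ extends to a trace-preserving normal $*$-homomorphism $\Delta_m\colon N\to N_m$. We use the same symbol for the induced isometry of $L^2$-spaces, and abbreviate $\Delta=\Delta_3$. Then
\begin{equation}\label{eq:quartic}
\langle x\otimes\bar y\otimes z,\Delta(x')\rangle=\sum_h x(h)\overline{y(h)}z(h)\overline{x'(h)},
\end{equation}
and similarly for $m=5$.

By Lemma \ref{lem:icc} we have $\Delta_m(N)'\cap N_m=\C$. Cutting down by $\Delta_m(p)$ gives
\begin{equation}\label{eq:commutant}
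\Delta_m(pNp)'\cap\Delta_m(p)N_m\Delta_m(p)=\C\Delta_m(p).
\end{equation}

Both $g\mapsto\Delta_m(a_g)$ and $g\mapsto a_g^{[m]}$ are projective representations with cocycle $c$. Hence
\[
\rho_m(g)\xi=\Delta_m(a_g)\,\xi\,(a_g^{[m]})^*
\]
is a genuine unitary representation of $G$ on $\K_m=\Delta_m(p)L^2(N_m)p^{[m]}$. Let $\zeta_m=\Delta_m(p)p^{[m]}\in\K_m$.

\begin{lemma}\label{lem:fixed}
Let $G_0\leq G$ be a subgroup.
\begin{enumerate}[(i)]
\item If $G_0$ is concentrated, the projection of $\zeta_m$ onto the $\rho_m(G_0)$-fixed vectors is a non-zero contraction in $N_m$.
\item If $\rho_3(G_0)$ has a non-zero fixed vector, then $G_0$ is concentrated.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) This projection is the vector of least norm in the closed convex hull of $\rho_m(G_0)\zeta_m$, so it is a contraction. It is non-zero because
\[
\langle\rho_m(g)\zeta_m,\zeta_m\rangle=\langle\Delta_m(a_g),a_g^{[m]}\rangle=\sum_h|a_g(h)|^{m+1}\geq\hgt(a_g)^{m+1}.
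\]

(ii) Let $\xi$ and $\eta$ be the canonical unitaries of $N_3$ indexed by $(h_1,h_2,h_3)$ and $(l_1,l_2,l_3)$. By H\"older's inequality,
\[
|\langle\Delta(a_g)\xi,\eta a_g^{[3]}\rangle|\leq\sum_h|a_g(h)|\prod_{i=1}^3|a_g(l_i^{-1}hh_i)|\leq\sum_h|a_g(h)|^4\leq\hgt(a_g)^2 .
\]
By density, $\hgt(a_{g_n})\to0$ implies that $\rho_3(g_n)\to0$ weakly. This excludes non-zero fixed vectors.
\end{proof}

\subsection{Gluing concentrated subgroups}
\begin{proposition}\label{prop:glue}
Suppose that $G=G_1\times G'$ with $G_1$ perfect and ICC, and let $G_2\leq G'$. If $G_1$ and $G_2$ are concentrated, then so is $G_1\times G_2$.
\end{proposition}
\begin{proof}
For $g'\in G'$, the map $g\mapsto u_gu_{g'}u_g^*u_{g'}^*$ is a character of $G_1$, hence trivial. Therefore $P=\theta(L_c(G_1))$ and $Q=\theta(L_c(G'))$ commute, and together they generate $pNp$. Put $P_3=P\bar\otimes\bar P\bar\otimes P$, with normalized trace $\tau_0$, and define $Q_3$ in the same way. These two algebras commute and generate $p^{[3]}N_3p^{[3]}$.

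Let $\mathcal F\neq0$ be the space of $\rho_3(G_1)$-fixed vectors. For $\xi,\eta\in\mathcal F$, the functional $x\mapsto\langle\xi x,\eta\rangle$ on $P_3$ is invariant under $\Ad(a_g^{[3]})$ for all $g\in G_1$. By Lemma \ref{lem:icc}, it equals $\langle\xi,\eta\rangle\tau_0$. Consequently, $\xi\otimes x\mapsto\xi x$ extends to an isometry
\[
J\colon\mathcal F\otimes L^2(P_3,\tau_0)\to\K_3 .
\]

We claim that $J$ is surjective. Its range is invariant under right multiplication by $P_3$. It is invariant under right multiplication by $Q_3$ and left multiplication by $\Delta(Q)$, because $\mathcal F$ is. It is invariant under left multiplication by $\Delta(P)$, because $\Delta(a_g)\xi x=\xi a_g^{[3]}x$ for $g\in G_1$. The projection onto the range is thus left multiplication by an element of the algebra in \eqref{eq:commutant}, which proves the claim.

For $g'\in G'$ we have $\rho_3(g')(\xi x)=(\rho_3(g')\xi)x$. So the representation of $G'$ on $\K_3$ is a multiple of its subrepresentation on $\mathcal F$. Since $G_2$ has a non-zero fixed vector in $\K_3$, it has one in $\mathcal F$. We conclude by Lemma \ref{lem:fixed}(ii).
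\end{proof}

\subsection{Construction of the group isomorphism}
\begin{theorem}[cf.\ \cite{IPV,KV,DV}]\label{thm:height}
If $G$ is concentrated, then $\theta$ is standard.
\end{theorem}
\begin{proof}
Let $Z_m\neq0$ be the fixed vector given by Lemma \ref{lem:fixed}(i), and write $Z=Z_3$.

\smallskip\noindent\emph{Step 1: the projection $p$ is $1$.}
Let $Y,Y'\in N_m\cap\K_m$ be fixed by $\rho_m(G)$. By \eqref{eq:commutant}, $Y'Y^*$ is a multiple of $\Delta_m(p)$. The element $Y^*Y$ of $p^{[m]}N_mp^{[m]}$ commutes with all $a_g^{[m]}$, so by Lemma \ref{lem:icc} it is a multiple of $p^{[m]}$.

Taking $Y=Y'=Z$, we see that $\Delta(p)$ and $p^{[3]}$ are equivalent. Hence $\tau(p)=\tau(p)^3$ and $p=1$. It also follows that $Z_m$ is a multiple of a unitary, and that every fixed vector in $N_m$ is a multiple of $Z_m$.

\smallskip\noindent\emph{Step 2: a family of compact operators.}
For $y,z\in L^2(N)$, define a bounded operator on $L^2(N)$ by
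\[
A_{y,z}x=\Delta^*\bigl(Z(x\otimes\bar y\otimes z)\bigr),
\]
where $\Delta^*$ is the adjoint of the isometry $\Delta$. Note that $\Delta^*(\Delta(a)\xi\Delta(a'))=a\Delta^*(\xi)a'$ for $a,a'\in N$. If $V$ is left multiplication by some $a_g$, or right multiplication by some $v_h$, it follows that
\begin{equation}\label{eq:equivariant}
A_{Vy,Vz}=VA_{y,z}V^* .
\end{equation}

The element $Z$ is a $2$-norm limit of convex combinations of the unitaries $\Delta(a_g)^*a_g^{[3]}$, hence also a strong limit. By \eqref{eq:quartic}, $\langle A_{y,z}x,x'\rangle$ is the limit of the corresponding convex combinations of the numbers
\begin{equation}\label{eq:average}
\sum_h(a_gx)(h)\,\overline{(a_gy)(h)}\,(a_gz)(h)\,\overline{(a_gx')(h)} .
\end{equation}
This gives the symmetries
\begin{equation}\label{eq:symmetries}
A_{y,z}x=A_{y,x}z,\qquad A_{y,z}^*=A_{z,y},
\end{equation}
and shows that $A_{y,y}\geq0$. If $x_1,\dots,x_n$ are orthonormal, then $\sum_i|(a_gx_i)(h)|^2\leq1$ for all $g$ and $h$. So \eqref{eq:average} also yields $\sum_i\langle A_{y,y}x_i,x_i\rangle\leq\|y\|_2^2$. Thus $A_{y,y}$ is of trace class, and by polarization every $A_{y,z}$ is compact. They do not all vanish, since $\langle A_{1,1}1,1\rangle=\langle Z,1\rangle=\|Z\|_2^2$.

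\smallskip\noindent\emph{Step 3: these operators commute.}
Let $Y=(\Delta\otimes\id\otimes\id)(Z)\,(Z\otimes1\otimes1)\in N_5$. As $\Delta_5=(\Delta\otimes\id\otimes\id)\circ\Delta$, using $\Delta(a_g)Z=Za_g^{[3]}$ twice shows that $\Delta_5(a_g)Y=Ya_g^{[5]}$. By Step 1, $Y$ is a multiple of $Z_5$.

Let $\sigma$ be the automorphism of $N_5$ that exchanges legs $2,3$ with legs $4,5$. It commutes with $\rho_5$ and fixes $1$. Hence it fixes $Z_5$, and therefore $Y$. The module property of $\Delta^*$ gives
\[
A_{y',z'}A_{y,z}x=\Delta_5^*\bigl(Y(x\otimes\bar y\otimes z\otimes\bar y'\otimes z')\bigr).
\]
Since $\Delta_5^*\sigma=\Delta_5^*$, the right-hand side is unchanged when $(y,z)$ and $(y',z')$ are exchanged.

\smallskip\noindent\emph{Step 4: an invariant family of lines.}
By the spectral theorem, there is a unit vector $e$ with $A_{y,z}e=\lambda(y,z)e$ for all $y,z$, where $\lambda$ is not identically zero. Let $\mathcal L$ be the set of lines spanned by such vectors. By \eqref{eq:symmetries},
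\[
\lambda(y,z)=\langle A_{y,e}z,e\rangle=\langle z,A_{e,y}e\rangle=\overline{\lambda(e,y)}\,\langle z,e\rangle .
\]
So the common kernel of the functionals $\lambda(y,\cdot)$ is $e^\perp$, and $\lambda$ determines the line $\C e$. Eigenvectors with different $\lambda$ are orthogonal, hence so are distinct lines in $\mathcal L$. By \eqref{eq:equivariant}, $\mathcal L$ is invariant under left multiplication by the $a_g$ and right multiplication by the $v_h$.

\smallskip\noindent\emph{Step 5: conclusion.}
Fix $e$ as above. Let $q\in N$ be its left support, so that $qL^2(N)$ is the closed span of the lines $\C ev_h$. The projections $a_gqa_g^*$ correspond in this way to $H$-orbits in $\mathcal L$, so any two of them are equal or orthogonal. They have the same non-zero trace, so there are only finitely many. Lemma \ref{lem:icc} gives $q=1$, and hence $\mathcal L$ is a single $H$-orbit.

As $N$ is finite, the right support of $e$ is also $1$. Thus $ev_h\in\C e$ forces $v_h$ to be a scalar, that is, $h=1$. The vectors $ev_h$ therefore form an orthonormal basis of $L^2(N)$, which means that $e$ is a unitary $w\in N$.

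Since $\C a_gw\in\mathcal L$, we get $w^*a_gw=\chi(g)v_{\delta(g)}$ for some $\chi(g)\in\T$ and $\delta(g)\in H$. The map $\delta$ is a homomorphism. It is injective because $a_g$ is not a scalar for $g\neq1$, and surjective because the $a_g$ generate $N$.
\end{proof}

\section{Superrigidity phenomena}\label{sec:super}

We now combine the two preceding sections.

\begin{theorem}[Superrigidity]\label{thm:super}
Let $G=G(X,x_0,K,K_0)$ be as in Notation \ref{not:boolean}. For every ICC group $H$, all $2$-cocycles $c,d$ and every projection $p\in L_d(H)$, each $*$-isomorphism $\theta\colon L_c(G)\to pL_d(H)p$ is standard.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:height}, it suffices to show that $G$ is concentrated. Suppose it is not. By Lemma \ref{lem:boolean} and Proposition \ref{prop:glue}, the clopen sets $b$ for which $G_b$ is concentrated form an ideal. This ideal is proper, so by compactness some $x\in X$ has no neighbourhood in it.

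Let $b$ be a clopen neighbourhood of $x$. The subgroup $\{f\in G_b\mid f(x)=1\}$ has finite index in $G_b$, so it is not concentrated by Lemma \ref{lem:sparse}(ii). The support of each of its elements is a clopen set missing $x$. We can therefore choose recursively elements $f_n\in G$ with pairwise disjoint supports missing $x$, and with $\hgt(a_{f_n})<1/n$.

Partition $\N$ into infinitely many infinite sets $I_i$, and put $b_i=\bigvee_{n\in I_i}\supp f_n$. The sets $b_i$ are pairwise disjoint and no $G_{b_i}$ is concentrated. This contradicts Theorem \ref{thm:unif}.
\end{proof}

\begin{corollary}\label{cor:A}
Theorem \ref{thm:A} holds.
\end{corollary}
\begin{proof}
The group in Theorem \ref{thm:A} is $G(X,x_0,K,K)$, where $X$ is the Stone space of the Lebesgue measure algebra. If $L(H)\cong L(G)$, then $L(H)$ is a II$_1$ factor and $H$ is ICC, so Theorem \ref{thm:super} applies. As the cocycles are trivial, $\chi$ is a character of the perfect group $G$, hence $\chi=1$. Finally, $L(G)\cong pL(G)p$ forces $p=1$, so the fundamental group is trivial.
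\end{proof}

For some groups the gluing step is not needed.

\begin{definition}
Given $L\in\N$, a group $G$ is \emph{$L$-bounded} if, for every increasing sequence of symmetric subsets $W_k$ with union $G$, there is some $k$ with $G=W_k^L$.
\end{definition}

\begin{proposition}\label{prop:bounded}
The conclusion of Theorem \ref{thm:super} holds for every $L$-bounded ICC group $G$. In particular, such a group is W*-superrigid.
\end{proposition}
\begin{proof}
Take $W_k=W(\|p\|_2/(2L),k)$, and apply Lemma \ref{lem:sparse}(i) and Theorem \ref{thm:height}.
\end{proof}

\begin{remark}
Bergman's argument in \cite{Ber} shows that the group of all permutations of $\N$ is $17$-bounded. As a discrete group it is therefore W*-superrigid.
\end{remark}

\section{A rigid hyperfinite factor}\label{sec:rigid}

We shall choose the group so that its automorphisms are easy to list, and then choose a cocycle that no outer automorphism preserves.

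\subsection{Two finite groups}
Let $K=A_7$, and let $K_0$ be the automorphism group of a Fano plane on $\{1,\dots,7\}$. It is simple of order $168$, so it lies in $A_7$. Its orbits on $3$-element subsets are the $7$ lines and the other $28$ triples, so its normalizer in $S_7$ preserves the lines. Hence
\begin{equation}\label{eq:fano}
N_{S_7}(K_0)=K_0\qquad\text{and}\qquad C_{S_7}(K_0)=1 .
\end{equation}

We use the classical facts that $\mathrm{Aut}(A_7)=S_7$ and $H^2(A_7,\T)\cong\mathbb Z/6$ \cite{Sch}. Let $\omega=e^{2\pi i/3}$, and fix a normalized cocycle $\gamma\colon A_7\times A_7\to\F_3$ such that $\omega^\gamma$ represents a class of order $3$. For commuting $k,l\in A_7$ put $\beta(k,l)=\gamma(k,l)-\gamma(l,k)$. This is the commutator of lifts of $k$ and $l$ to the associated central extension. It is thus invariant under conjugation by $A_7$, and biadditive on abelian subgroups.

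The elements $r_1=(1\,2\,3)$ and $r_2=(4\,5\,6)$ generate a Sylow $3$-subgroup, on which the class of $\omega^\gamma$ remains non-trivial. Symmetric $\T$-valued cocycles on abelian groups are coboundaries, so $\beta(r_1,r_2)\neq0$. Replacing $\gamma$ by $-\gamma$ if needed, we may assume that $\beta(r_1,r_2)=1$. The transposition $(1\,2)$ inverts $r_1$ and fixes $r_2$, whence
\begin{equation}\label{eq:sign}
\beta(\varphi r_1\varphi^{-1},\varphi r_2\varphi^{-1})=\sgn(\varphi)\qquad\text{for all }\varphi\in S_7 .
\end{equation}

\subsection{The group and its automorphisms}
For the rest of this section, $X$ is the Stone space of the Lebesgue measure algebra and $G=G(X,x_0,A_7,K_0)$. Every non-empty clopen set has exactly $\cc$ clopen subsets, so $|G|=\cc$. The measure algebra is countably generated as a complete Boolean algebra, so $X$ has at most $\cc$ homeomorphisms.

\begin{lemma}\label{lem:aut}
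For every automorphism $\delta$ of $G$ there are a homeomorphism $T$ of $X$ fixing $x_0$ and a function $\varphi\in C(X,S_7)$ with $\varphi(x_0)\in K_0$, such that
\[
\delta(f)(x)=\varphi(x)f(T^{-1}x)\varphi(x)^{-1}\qquad(f\in G,\ x\in X).
\]
\end{lemma}
\begin{proof}
Let $\pi$ be a homomorphism of $G$ onto a non-abelian simple group. For every clopen $b$, the images of $G_b$ and $G_{X\smallsetminus b}$ are commuting normal subgroups that generate $\pi(G)$. So exactly one of them is trivial. The sets $b$ with $\pi(G_b)=1$ thus form a maximal ideal, and $\pi$ factors through the evaluation $\ev_y$ at a unique point $y$. As $\ev_y(G)$ is simple, $\ker\pi=\ker\ev_y$.

Apply this to the maps $\ev_x\circ\delta$ and $\ev_x\circ\delta^{-1}$. We obtain a bijection $T$ of $X$ such that $\ev_x\circ\delta$ and $\ev_{T^{-1}x}$ have the same kernel. It fixes $x_0$, since $K_0\not\cong A_7$. It is a homeomorphism, since $\supp\delta(f)=T(\supp f)$ and every clopen set is a support.

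For $x\neq x_0$, there is now a unique $\varphi(x)\in S_7$ for which the desired formula holds. Taking $f=k_b$ with $x_0\notin b$ shows that $\varphi$ is locally constant on $X\smallsetminus\{x_0\}$. Next take for $f$ the constant functions $k\in K_0$. For all $x\neq x_0$ in some neighbourhood of $x_0$, we get
\[
\varphi(x)k\varphi(x)^{-1}=\delta(k)(x_0)\in K_0\qquad(k\in K_0).
\]
By \eqref{eq:fano}, $\varphi$ is constant on this punctured neighbourhood, with value in $K_0$. Let $\varphi(x_0)$ be that value. The formula then holds at $x_0$ by continuity.
\end{proof}

\subsection{The cocycle}
Let $V=\{F\in C(X,\F_3)\mid F(x_0)=0\}$. Call a triple $(\eta,s,T)$ \emph{admissible} if $\eta\in\{\pm1\}$, $s\in C(X,\{\pm1\})$ satisfies $s(x_0)=1$, and $T$ is a homeomorphism fixing $x_0$.

\begin{lemma}\label{lem:generic}
There is a linear map $\nu\colon C(X,\F_3)\to\F_3$ such that $(1,1,\id)$ is the only admissible triple satisfying
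\begin{equation}\label{eq:invariance}
\nu(F)=\eta\,\nu\bigl(s\cdot(F\circ T^{-1})\bigr)\qquad\text{for all }F\in V.
\end{equation}
\end{lemma}
\begin{proof}
Fix an admissible triple other than $(1,1,\id)$, and consider the linear map $S(F)=F-\eta s\cdot(F\circ T^{-1})$ on $V$. We claim that $S$ is injective on the functions supported in some non-empty clopen set $b\not\ni x_0$. If $T\neq\id$, choose $b$ disjoint from $Tb$. If $T=\id$, then $\eta s$ is not identically $1$, because $s(x_0)=1$ and $(\eta,s)\neq(1,1)$. In that case choose $b$ inside $\{\eta s=-1\}$. In both cases the claim holds, so the range of $S$ has dimension $\cc$.

There are at most $\cc$ admissible triples. By transfinite recursion we may pick one vector in the range of each of these maps $S$, in such a way that the chosen vectors are linearly independent. Let $\nu$ take the value $1$ on all of them.
\end{proof}

Fix such a $\nu$. For $f,g\in G$ let $\gamma(f,g)\in C(X,\F_3)$ be computed pointwise, and put
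\[
c(f,g)=\omega^{\nu(\gamma(f,g))}.
\]
This is a normalized $2$-cocycle. If $f$ and $g$ commute, then in $L_c(G)$ we have
\begin{equation}\label{eq:pairing}
u_fu_gu_f^*u_g^*=\omega^{\nu(\beta(f,g))}.
\end{equation}

\begin{theorem}\label{thm:rigid}
The factor $M=L_c(G)$ has all the properties stated in Theorem \ref{thm:B}.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:boolean}, $M$ is a hyperfinite II$_1$ factor of density character $\cc$. Consider a $*$-isomorphism $\theta\colon L_c(G)\to pL_{c^\eta}(G)p$ with $\eta\in\{\pm1\}$. It suffices to show that $p=1$, $\eta=1$ and $\theta$ is inner. Indeed, $M\cong M^t$ implies $M\cong M^{1/t}$, and $M^{\op}\cong M^t$ implies that $M$ is isomorphic to both $(M^{\op})^t$ and $(M^{\op})^{1/t}$. So corners account for all amplifications.

By Theorem \ref{thm:super}, $\theta$ is standard, with some $\delta\in\mathrm{Aut}(G)$. Let $T$ and $\varphi$ be given by Lemma \ref{lem:aut}, and put $s=\sgn\circ\varphi$. The triple $(\eta,s,T)$ is admissible because $K_0\leq A_7$.

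For a clopen set $b\not\ni x_0$, apply $\theta$ to \eqref{eq:pairing} with $f=(r_1)_b$ and $g=(r_2)_b$. Using \eqref{eq:sign}, we obtain
\[
\nu(1_b)=\eta\,\nu\bigl(\beta(\delta(f),\delta(g))\bigr)=\eta\,\nu(s\cdot1_{Tb}).
\]
The functions $1_b$ span $V$, so \eqref{eq:invariance} holds. Hence $\eta=1$, $s=1$ and $T=\id$. This means that $\varphi\in G$ and that $\delta$ is conjugation by $\varphi$.

After composing with an inner automorphism, $\theta$ therefore has the form $u_g\mapsto\chi(g)u_g$. Here $\chi$ is a character of $G$, and it is trivial because $G$ is perfect.
\end{proof}

\section{Groups and factors of size $\aleph_1$}\label{sec:aleph}

In this last section we replace the Baire Category Theorem by the following theorem of Todor\v{c}evi\'c \cite{Tod}: \emph{there is a colouring of the pairs $\alpha<\beta<\omega_1$ with $\aleph_1$ colours such that every colour occurs on the pairs from any uncountable subset of $\omega_1$.} Corson and Shelah \cite{CS} used such colourings to construct strongly bounded groups of cardinality $\aleph_1$. Here we need to preserve local finiteness.

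A locally finite group $\Gamma$ is \emph{universal} if, for all finite groups $F\leq F'$, every embedding of $F$ into $\Gamma$ extends to $F'$. This class is closed under unions of chains. By Hall \cite{Hal} (see also \cite[Chapter 6]{KW}), universal groups are infinite and simple, and every infinite locally finite group embeds into a universal group of the same cardinality.

Let $\Gamma$ be universal. Every element of $\Gamma$ is a product of two involutions, since finite cyclic groups embed into dihedral groups. Any two involutions $t,t'$ are conjugate by an involution, since the finite group $\langle t,t'\rangle$ has an automorphism exchanging them.

\begin{lemma}\label{lem:gadget}
Every universal group $\Gamma$ of cardinality $\aleph_1$ embeds into a locally finite group $\hat\Gamma$ of cardinality $\aleph_1$ with the following property. For every increasing sequence of symmetric subsets $W_k$ with union $\hat\Gamma$, there is some $k$ with $\Gamma\subseteq W_k^{38}$.
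\end{lemma}
\begin{proof}
Choose a colouring $\kappa$ as above, whose colours are the involutions of $\Gamma$. Let $A$ be the free nilpotent group of class $2$ and exponent $3$ on generators $(y_\alpha)_{\alpha<\omega_1}$. It is locally finite, and the elements $z_{\alpha\beta}=[y_\alpha,y_\beta]$, for $\alpha<\beta$, form an $\F_3$-basis of its commutator subgroup. Put $T_\beta=\{z_{\alpha\beta}\mid\alpha<\beta\}$. By linear independence, $aT_\beta\cap a'T_{\beta'}$ has at most one element whenever $(a,\beta)\neq(a',\beta')$.

We work in the unrestricted wreath product $\Gamma^A\rtimes A$, and identify $\Gamma$ with the functions supported at $1\in A$. Let $x_\beta\in\Gamma^A$ be supported on $T_\beta$, with $x_\beta(z_{\alpha\beta})=\kappa(\alpha,\beta)$. Let $\hat\Gamma$ be generated by $\Gamma$, $A$ and the $x_\beta$.

The finitely supported functions form a locally finite normal subgroup of $\hat\Gamma$. Modulo this subgroup, the $A$-translates of the $x_\beta$ commute with each other and have order at most $2$. So the quotient is an extension of $A$ by an elementary abelian $2$-group. Local finiteness is preserved by extensions, hence $\hat\Gamma$ is locally finite.

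Fix an involution $t\in\Gamma$. Given the sets $W_k$, choose $k$ so that $W=W_k$ contains $t$, and contains $x_\beta$ and $y_\beta$ for all $\beta$ in an uncountable set $S$. Let $t'\in\Gamma$ be an involution, and write $t'=rtr$ with $r$ an involution. There are $\alpha<\beta$ in $S$ with $\kappa(\alpha,\beta)=r$. The function $x=z_{\alpha\beta}^{-1}x_\beta z_{\alpha\beta}$ belongs to $W^9$ and takes the value $r$ at $1$. Thus $t'=xtx^{-1}\in W^{19}$, and therefore $\Gamma\subseteq W^{38}$.
\end{proof}

\begin{theorem}\label{thm:aleph}
Every locally finite group of cardinality at most $\aleph_1$ embeds into a $38$-bounded universal group $\Gamma$ of cardinality $\aleph_1$. Such a group $\Gamma$ is simple and W*-superrigid.
\end{theorem}
\begin{proof}
Build a chain $(\Gamma_\xi)_{\xi<\omega_1}$ of universal groups of cardinality $\aleph_1$ as follows. Let $\Gamma_0$ contain the given group, let $\Gamma_{\xi+1}$ contain $\hat\Gamma_\xi$, and take unions at limit stages. Let $\Gamma$ be the union of the chain.

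Given an increasing cover of $\Gamma$ by symmetric sets $W_k$, Lemma \ref{lem:gadget} provides integers $k(\xi)$ with $\Gamma_\xi\subseteq W_{k(\xi)}^{38}$. Some value $k$ occurs for unboundedly many $\xi$, and then $\Gamma=W_k^{38}$. Infinite simple groups are ICC, so Proposition \ref{prop:bounded} applies.
\end{proof}

\begin{corollary}\label{cor:aleph}
There is a hyperfinite II$_1$ factor of density character $\aleph_1$ that has trivial fundamental group and is not anti-isomorphic to any of its amplifications.
\end{corollary}
\begin{proof}
Let $\Gamma$ be as in Theorem \ref{thm:aleph}, and let $K_0$, $\gamma$, $r_1$, $r_2$ be as in Section \ref{sec:rigid}. Consider the $15$-element set $\Omega=A_7/K_0$ and the group $G=\Gamma^\Omega\rtimes A_7$. It is locally finite and $(15\cdot38+1)$-bounded. It is ICC, since $\Gamma$ is ICC and $A_7$ acts faithfully on $\Omega$. Let $c$ be the pullback of $\omega^\gamma$ to $G$.

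By Proposition \ref{prop:bounded}, every isomorphism $L_c(G)\to pL_{c^\eta}(G)p$ with $\eta\in\{\pm1\}$ is standard. In particular $p=1$. As in the proof of Theorem \ref{thm:rigid}, it only remains to exclude $\eta=-1$.

Let $\delta$ be the associated automorphism of $G$. It preserves $\Gamma^\Omega$, which is the smallest subgroup of finite index, and it permutes the simple factors of $\Gamma^\Omega$. On the quotient $A_7$ it therefore induces conjugation by some $\varphi\in S_7$ that carries $K_0$ to another point stabilizer. So $\varphi K_0\varphi^{-1}$ is conjugate to $K_0$ within $A_7$, and \eqref{eq:fano} shows that $\varphi$ is even. Comparing the scalar commutator of $u_{r_1}$ and $u_{r_2}$ with that of their images, \eqref{eq:sign} gives $1=\eta\sgn(\varphi)=\eta$.
\end{proof}

\end{document}
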